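# A counterexample to Teissier's conjecture on the Łojasiewicz exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Teissier's conjecture (1977) asserts that the Łojasiewicz exponent is constant in μ-constant families of isolated hypersurface singularities. We disprove it in every dimension n ≥ 3 with an explicit topologically trivial family. We then determine, up to a constant factor, all the ways in which the exponent can vary. Specialization of integral dependence forces it to be lower semicontinuous, and there is no other restriction, already for surfaces in ℂ³.

## 1. Introduction

Let $f:(\mathbb C^n,0)\to(\mathbb C,0)$ have an isolated critical point, with Milnor number $\mu(f)$. Its *Łojasiewicz exponent* is
$$\mathcal L(f)=\inf\{\theta>0:\ |\nabla f(p)|\ge c|p|^\theta \text{ near } 0 \text{ for some } c>0\}.$$

A holomorphic family $(f_t)$ with $f_t(0)=0$ is *μ-constant* if the Milnor number at the origin does not depend on $t$. It is *topologically trivial* if there is a homeomorphism germ $(p,t)\mapsto(\Phi_t(p),t)$ with $\Phi_t(0)=0$ and $f_t\circ\Phi_t=f_0$.

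The following question from [T] is known as Teissier's conjecture; see [P, Remark 2.6] and [Br].

> **Conjecture.** In a μ-constant family, $\mathcal L(f_t)$ is constant.

### Previous results

Teissier [T] proved that $\mathcal L(f_t)\ge\mathcal L(f_0)$ for small $t$ in every μ-constant family. Płoski [P] and Rodak [R] extended this to families of finite maps and of ideals with constant multiplicity. Equality was known in these cases:

- $n=2$, and families with constant $\mu^*$-sequence (Teissier [T]);
- deformations of weighted homogeneous germs (Krasiński–Oleksik–Płoski [KOP] for $n=3$; Brzostowski [Br] and Abderrahmane [A] in general);
- Newton non-degenerate families in $\mathbb C^3$ (Brzostowski–Krasiński–Oleksik [BKO]);
- bi-Lipschitz trivial families (Bivià-Ausina–Fukui [BF]).

The general case is recorded as open in [Bi].

Two neighbouring problems have recently received positive answers. Every μ-constant family is equimultiple [FP], and one-parameter μ-constant families in $\mathbb C^3$ are topologically trivial [O1]. Multiplicity itself is not a topological invariant [O2], but those examples lie in dimension greater than three and cannot be joined by a μ-constant family. We use none of these three results.

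### New results

**Theorem A.** *For an integer $N\ge7$, let*
$$f_t=(z^2-y^3)^2+z^2(xy-tz)^2+(x^2-t^2y)^6+y^N .$$
*For small $t$ this family is topologically trivial, $\mu(f_t)=2N+153$, and*
$$\mathcal L(f_0)=\max(N,12)-1,\qquad \mathcal L(f_t)=2N-1\quad(t\ne0).$$

For $N=7$ the exponent jumps from 11 to 13. Adding squares of new variables changes neither $\mu$ nor $\mathcal L$. So the conjecture fails for every $n\ge3$.

The degree of $C^0$-sufficiency of $f$ is $\lfloor\mathcal L\rfloor+1$, and the best exponent $\vartheta$ in $|\nabla f|\ge c|f|^\vartheta$ is $\mathcal L/(\mathcal L+1)$; see [T]. Hence none of these three numbers is a topological invariant of surface singularities in $\mathbb C^3$.

Our second theorem says what remains true. Equimultiple families of modules and their exponents are defined in §7. They include the Jacobian ideals of μ-constant families.

**Theorem B.** *Let $(T,0)$ be a reduced complex analytic germ, and let $\varphi:T\to\mathbb Q_{>0}$ take finitely many values. The following conditions on the germ of $\varphi$ are equivalent.*

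(a) *Every sublevel set $\{\varphi\le\alpha\}$ is a closed analytic subset.*

(b) *A positive multiple of $\varphi$ equals $\tau\mapsto\mathcal L(\mathcal M_\tau)$ for some equimultiple family of modules over $T$.*

(c) *A positive multiple of $\varphi$ equals $\tau\mapsto\mathcal L(f_\tau)$ for some μ-constant family over $T$.*

(d) *For every $n\ge3$ and every sufficiently large and divisible integer $\kappa$, there is a μ-constant, topologically trivial family of polynomials $f_\tau$ on $\mathbb C^n$ with $\mathcal L(f_\tau)=\kappa\varphi(\tau)$.*

The main new implication is (a)⇒(d). The implication (b)⇒(a) extends the semicontinuity theorems above to modules on singular spaces.

**Corollary C.**

1. *For every integer $a\ge2$ there is a μ-constant, topologically trivial one-parameter family in $\mathbb C^3$ with $\mathcal L(f_0)=2a(a+1)-1$ and $\mathcal L(f_t)=2a^2(a+1)-1$ for $t\ne0$. Thus no universal bound $\mathcal L(f_t)\le C\,\mathcal L(f_0)^\gamma$ holds with $\gamma<3/2$.*
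2. *The conjecture also fails for linear families $f+tg$.*

### Method and credits

In §7 we use the viewpoint of Gaffney and Kleiman [GK], who build on Teissier's principle of specialization of integral dependence. In that viewpoint, equisingularity is the integral dependence of the parameter derivatives on a Jacobian module. Such dependence specializes when the multiplicity is constant, because the exceptional divisor then has no component over a special parameter value.

The specialization principle gives (b)⇒(a). For the converse, we use a weighted Jacobian ideal (analogous to $\mathfrak m\cdot J(f)$, which governs the condition $\mathrm W_f$ in [GK, §6]). We arrange that, after a weighted blow-up, this ideal has a local normal form independent of $t$. That gives topological triviality.

The normal form does not see the maximal ideal, and the exponent does. The exponent is attained near the curve
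$$s\mapsto(ts,\ s^a,\ s^{a+1}),$$
along which $f_t$ has constant order. This curve has multiplicity $1$ for $t\neq0$ and multiplicity $a$ for $t=0$.

Our functions are variants of the weighted Lê–Yomdin singularities of [ABLM]. Topologically trivial families whose critical curve changes multiplicity were found by Fernández de Bobadilla [F]. The vector field in §4 is the weighted Kuo field of Păunescu [Pa].

## 2. The construction

Fix integers $a\ge2$ and $r\ge1$, and put
$$b=a+1,\qquad d=2rab.$$
Give $p=(x,y,z)$ the weights $(w_1,w_2,w_3)=(1,a,b)$, and write $s\cdot p=(sx,s^ay,s^bz)$. In §§2–6, "degree" and "homogeneous" refer to these weights.

For $t=(t_1,\dots,t_r)\in\mathbb C^r$ and $1\le j\le r$, consider the orbit
$$O_j(t)=\mathbb C^*\cdot(jt_j,\,1,\,j).$$
The homogeneous polynomials
$$A_j=z^a-j^ay^b,\qquad U_j=xy-t_jz,\qquad V_j=x^a-(jt_j)^ay$$
vanish on $O_j(t)$. Their degrees are $ab$, $b$ and $a$. Put
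$$P=\prod_iA_i,\qquad P_j=P/A_j,\qquad B_j=z^{a-1}U_jP_j,\qquad W=\prod_iV_i^{\,b}.$$
Each of $P,B_1,\dots,B_r,W$ has degree $d/2$ and vanishes on all the orbits $O_j(t)$. For nonzero constants $\lambda_0,\dots,\lambda_r$, let
$$F_t=P^2+\sum_{j=1}^r\lambda_jB_j^2+\lambda_0W^2 .$$

**Lemma 2.1.** *For general $\lambda_0,\dots,\lambda_r$ the following holds:*

$(*)$ *the critical set of $F_0$ is $\{0\}\cup O_1(0)\cup\dots\cup O_r(0)$.*

*Proof.* At $t=0$ we have $W=x^{d/2}$, and $x$ divides every $B_j$. So the base locus of the linear system spanned by $P^2$, the $B_j^2$ and $W^2$ is $\{x=P=0\}$. This is the set in $(*)$, since a nonzero point with $x=A_j=0$ equals $s\cdot(0,1,j)$ for $s=z/(jy)$.

Every base point is critical, because $F_0$ is a combination of squares of functions vanishing there. Conversely, Euler's identity puts every critical point on $\{F_0=0\}$. By Bertini's theorem, a general divisor of the system is smooth outside the base locus. ∎

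Fix nonzero constants satisfying $(*)$, and fix integers $D_1,\dots,D_r>d$. The integer $D_j-2(r-1)ab$ exceeds $2ab$, and $a,b$ are coprime. So it is the degree of a monomial $M_j$ in $y,z$. Then $G_j(y,z)=M_jP_j^2$ is homogeneous of degree $D_j$. Define
$$f_t=F_t+G_1+\dots+G_r. \tag{1}$$
Finally, put
$$m_j(t)=\begin{cases}1,&t_j\ne0,\\ a,&t_j=0,\end{cases}\qquad\qquad E(t)=\max_j\frac{D_j}{m_j(t)} .$$

**Theorem 2.2.** *For $t$ in a neighbourhood of $0\in\mathbb C^r$, the family (1) is μ-constant and topologically trivial, and*
$$E(t)\ \le\ \mathcal L(f_t)+1\ \le\ \max\{d,E(t)\}.$$

The proof occupies §§3–5. We write $f(p,t)=f_t(p)$. The subscripts $x,y,z,s,u,v$ denote partial derivatives, and $\nabla$ is the gradient in $p$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to positive constants.

## 3. The weighted Jacobian ideal

### Near an orbit

Fix $j$ and put $k=D_j-d\ge1$. Substitute
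$$x=s(jt_j+u),\qquad y=s^a,\qquad z=s^b(j+v). \tag{2}$$
For $s\ne0$ this is a local biholomorphism, and $u=v=0$ corresponds to $O_j(t)$. We obtain
$$f=s^dh,\qquad h=H(s,u,v,t)+s^kg(v),$$
where $g(v)=G_j(1,j+v)$ and
$$H=F_t(jt_j+u,\,1,\,j+v)+\sum_{i\ne j}s^{D_i-d}\,G_i(1,j+v).$$
We have $g(0)\neq0$, since $P_j(1,j)\ne0$.

The polynomials $P,B_i,W$ vanish on $O_j(t)$, and $A_j^2$ divides $G_i$ for $i\ne j$. Hence
$$H\in(u,v)^2\,\mathbb C[s,u,v,t].$$

To find the quadratic part of $H$ at $s=0$, $t=0$, evaluate at the point $(u,1,j+v)$. The linear part of $P$ is a nonzero multiple of $v$, and that of $B_j$ is a nonzero multiple of $u$. The other $B_i$ are divisible by $uv$, and $W=u^{d/2}$. Therefore
$$H(0,u,v,0)=c_1u^2+c_2v^2+\text{higher order terms},\qquad c_1c_2\ne0. \tag{3}$$

Put $\hat h=sh_s+d\cdot h$. Then
$$\hat h\equiv D_j\,s^kg(v)\pmod{(u,v)^2}. \tag{4}$$
Differentiating $f=s^dh$ in $u$, $v$ and $s$ gives
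$$\begin{aligned}
sf_x&=s^dh_u,\\
s^bf_z&=s^dh_v,\\
a\,s^af_y&=s^d\bigl(\hat h-(jt_j+u)h_u-b(j+v)h_v\bigr).
\end{aligned} \tag{5}$$

**Lemma 3.1.** *Let $R=\mathbb C\{s,u,v,t\}$. After the substitution (2):*

1. *$(sf_x,\ s^af_y,\ s^bf_z)=s^d\,(u,v,s^k)$ as ideals of $R$.*
2. *$\partial f/\partial t_i\in s^d\,(u,v)$ for every $i$.*
3. *$s^{D_j}\in(xf_x,\ yf_y,\ zf_z)$ in $R/(t_j)$.*

*Proof.* (1) By (3), we can write $(H_u,H_v)^{\mathsf T}=Q\,(u,v)^{\mathsf T}$, where $Q$ is a matrix over $R$ with $Q(0)=\operatorname{diag}(2c_1,2c_2)$. Thus
$$\binom{h_u}{h_v}=Q\binom uv+\binom{0}{s^kg'(v)}. \tag{6}$$
Together with (4), this expresses $(h_u,h_v,\hat h)$ in terms of $(u,v,s^k)$ by a $3\times3$ matrix over $R$. At the origin this matrix is upper triangular, with diagonal entries $2c_1,\,2c_2,\,D_jg(0)$. It is therefore invertible. Now apply (5).

(2) We have
$$\frac{\partial f}{\partial t_i}=2\sum_l\lambda_lB_l\frac{\partial B_l}{\partial t_i}+2\lambda_0W\frac{\partial W}{\partial t_i}.$$
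This polynomial is homogeneous of degree $d$ and vanishes on $O_j(t)$ for every $t$.

(3) When $t_j=0$ we have $x=su$. By (5), the ideal in question is $s^dI$, where $I=(uh_u,\,h_v,\,\hat h)$. We must show that $s^k\in I$.

The second row of (6) gives $v\in(h_v,u,s^k)$. Inverting $Q$ gives $u\in(h_u,h_v,s^k)$, and so $u^2\in I+(us^k)$. Hence
$$(u,v)^2\subset I+s^k\,(u,s^k).$$
By (4), $\hat h$ is congruent modulo $I$ to $s^k$ times a unit. Since $\hat h\in I$, we get $s^k\in I$. ∎

### Uniform estimates

Put
$$\rho(p)=\bigl(|x|^{2ab}+|y|^{2b}+|z|^{2a}\bigr)^{1/(2ab)},\qquad
\|\nabla f\|_w^2=\rho^2|f_x|^2+\rho^{2a}|f_y|^2+\rho^{2b}|f_z|^2 .$$
Then $\rho(s\cdot p)=|s|\rho(p)$.

Choose $0<\varepsilon<1/2$ such that, for each $j$, the relations of Lemma 3.1 hold with bounded holomorphic coefficients, and $Q$ is invertible, on $|s|,|u|,|v|,|t|<\varepsilon$. Let $\Omega_j$ be the set of pairs $(p,t)$ given by (2) with $s\in\mathbb C^*$ and $|u|,|v|,|t|<\varepsilon$. This set is open and $\mathbb C^*$-invariant, and it contains $O_j(0)\times\{0\}$. On it, $|s|\le\rho\lesssim|s|$.

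**Proposition 3.2.** *The following estimates hold uniformly for small $t$ and small $p\ne0$:*
$$\|\nabla f\|_w\asymp\rho^d\bigl(|u|+|v|+\rho^{D_j-d}\bigr)\quad\text{on }\Omega_j, \tag{7}$$
$$\|\nabla f\|_w\asymp\rho^d\quad\text{outside }\textstyle\bigcup_j\Omega_j, \tag{8}$$
$$|\partial f/\partial t_i|\lesssim\|\nabla f\|_w\quad\text{everywhere.} \tag{9}$$

*Proof.* Parts 1 and 2 of Lemma 3.1 give (7), and they give (9) on each $\Omega_j$.

The set
$$K_\delta=\{(q,t):\rho(q)=1,\ |t|\le\delta\}\setminus\textstyle\bigcup_j\Omega_j$$
is compact. By $(*)$, $\nabla F_0$ has no zero on its slice $t=0$. So for small $\delta$ we have $|\nabla F_t(q)|\asymp1$ on $K_\delta$.

A point outside all the $\Omega_j$ with $|t|\le\delta$ has the form $p=\rho\cdot q$ with $(q,t)\in K_\delta$. Since every $D_j$ exceeds $d$,
$$\rho^{w_l}\,\partial_lf(p,t)=\rho^d\bigl(\partial_lF_t(q)+O(\rho)\bigr),\qquad l=1,2,3.$$
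This proves (8). Finally, $\partial f/\partial t_i$ is homogeneous of degree $d$, hence is $O(\rho^d)$. This gives (9) outside the $\Omega_j$. ∎

Estimate (9) is the weighted analogue of the integral dependence condition for $\mathrm W_f$ in [GK, Proposition 6.1].

## 4. Constancy of μ and topological triviality

By (7) and (8), there is a fixed ball in which $0$ is the only critical point of $f_t$, for all small $t$. So $\mu(f_t)$ is the degree of $\nabla f_t/|\nabla f_t|$ on a fixed sphere, and it is constant.

For $p\ne0$, define smooth vector fields $\xi^{1},\dots,\xi^r$ with components
$$\xi^i_l(p,t)=-\frac{\partial f}{\partial t_i}\cdot\frac{\rho^{2w_l}\,\overline{\partial_lf}}{\|\nabla f\|_w^2},\qquad l=1,2,3.$$
Then $\sum_l\xi^i_l\,\partial_lf=-\partial f/\partial t_i$. By (9), $|\xi^i_l|\lesssim\rho^{w_l}$.

For a given small $t$, solve
$$\frac{dp}{d\sigma}=\sum_it_i\,\xi^i(p,\sigma t),\qquad 0\le\sigma\le1.$$
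The value $f(p(\sigma),\sigma t)$ is constant along solutions. By homogeneity, the derivatives of $\rho$ in the $l$-th coordinate and its conjugate are $O(\rho^{1-w_l})$. Hence $|d\log\rho/d\sigma|\le C|t|$, and
$$e^{-C|t|}\rho(p(0))\le\rho(p(\sigma))\le e^{C|t|}\rho(p(0)). \tag{10}$$

So a solution starting at a small $p(0)\ne0$ neither reaches the origin nor leaves the region where the estimates hold. It therefore exists on $[0,1]$. Put $\Phi_t(p(0))=p(1)$ and $\Phi_t(0)=0$.

The map $(p,t)\mapsto(\Phi_t(p),t)$ is smooth where $p\ne0$. By (10) it is continuous along $p=0$. Solving the equation backwards gives an inverse with the same properties. Since $f_t\circ\Phi_t=f_0$, the family is topologically trivial.

## 5. The Łojasiewicz exponent

Fix a small $t$. Constants may now depend on $t$.

### Upper bound

Put $\theta=\max\{d,E(t)\}$. We show that $|p|\,|\nabla f|\gtrsim|p|^\theta$ near $0$. For $\rho\le1$ we have
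$$|p|\lesssim\rho,\qquad \|\nabla f\|_w\le\rho\,|\nabla f|.$$

*Outside all the $\Omega_j$.* Estimate (8) gives $|\nabla f|\gtrsim\rho^{d-1}\gtrsim|p|^{d-1}$, and $d\le\theta$.

*On $\Omega_j$ with $t_j\ne0$.* Estimate (7) gives $|\nabla f|\gtrsim\rho^{D_j-1}\gtrsim|p|^{D_j-1}$, and $D_j\le\theta$.

*On $\Omega_j$ with $t_j=0$.* Here $x=su$ and $|y|+|z|\asymp|s|^a$. By (7),
$$|\nabla f|\gtrsim|s|^{d-1}|u|\ge|x|^{d-1}.$$
By Lemma 3.1(3),
$$|p|\,|\nabla f|\gtrsim|xf_x|+|yf_y|+|zf_z|\gtrsim|s|^{D_j}\asymp(|y|+|z|)^{D_j/a}.$$
Combining the two gives
$$|p|\,|\nabla f|\gtrsim|x|^d+(|y|+|z|)^{D_j/a}\gtrsim|p|^\theta .$$

Thus $\mathcal L(f_t)+1\le\theta$.

### Lower bound

Fix $j$ and use the notation of §3. Consider the system of two equations
$$\begin{cases}(jt_j+u)h_u-\hat h=0,\quad h_v=0,&\text{if }t_j\ne0,\\[2pt] h_u=0,\quad h_v=0,&\text{if }t_j=0.\end{cases}$$
By (5), for $s\neq0$ it says $f_y=f_z=0$ in the first case, and $f_x=f_z=0$ in the second.

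By (4) and (6), the left sides are $O(s^k)$ on $u=v=0$. Their Jacobian determinant in $(u,v)$ at $s=u=v=0$ is $jt_j\det Q$ in the first case and $\det Q$ in the second. In either case it is nonzero. The implicit function theorem gives a holomorphic solution with $u(s),v(s)=O(s^k)$.

Let $\gamma(s)$ be the arc in $\mathbb C^3$ obtained from this solution by (2). Since $H\in(u,v)^2$,
$$f_t(\gamma(s))=g(0)\,s^{D_j}\,(1+O(s)),$$
and so $|(f_t\circ\gamma)'(s)|\asymp|s|^{D_j-1}$.

*If $t_j\ne0$,* then $(f_t\circ\gamma)'=f_x\,x'(s)$, with $x'(0)=jt_j\ne0$. So $|\nabla f(\gamma)|\asymp|s|^{D_j-1}$ and $|\gamma|\asymp|s|$. Hence $\mathcal L(f_t)\ge D_j-1$.

*If $t_j=0$,* then $(f_t\circ\gamma)'=f_y\cdot as^{a-1}$. So $|\nabla f(\gamma)|\asymp|s|^{D_j-a}$, while $|\gamma|\ge|s|^a$. Hence $\mathcal L(f_t)\ge D_j/a-1$.

Taking the maximum over $j$ gives $\mathcal L(f_t)+1\ge E(t)$. This completes the proof of Theorem 2.2. ∎

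## 6. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** The family is (1) with $a=2$, $r=1$, $\lambda_0=\lambda_1=1$ and $G_1=y^N$. Thus $d=12$ and $D_1=2N$.

We first check $(*)$. With $A=z^2-y^3$, we have $F_0=A^2+x^2y^2z^2+x^{12}$, and
$$\partial_xF_0=2x(y^2z^2+6x^{10}),\qquad \partial_yF_0=2y(x^2z^2-3yA),\qquad \partial_zF_0=2z(2A+x^2y^2).$$
If $x=0$, these vanish exactly when $A=0$.

Suppose they vanish at a point with $x\ne0$. Then $y^2z^2=-6x^{10}$, so $yz\ne0$. The other two equations give $3yA=x^2z^2$ and $2A=-x^2y^2$. It follows in turn that
$$z^2=-\tfrac32y^3,\qquad A=-\tfrac52y^3,\qquad x^2=5y.$$
The first equation now reads $\tfrac32y^5=6\cdot5^5y^5$, which is impossible. So $(*)$ holds.

Theorem 2.2 gives topological triviality, constancy of $\mu$, and $\mathcal L(f_t)=2N-1$ for $t\ne0$. It also gives
$$N\le\mathcal L(f_0)+1\le\max(N,12).$$
On the $x$-axis, $\nabla f_0=(12x^{11},0,0)$, so $\mathcal L(f_0)\ge11$. This determines $\mathcal L(f_0)$.

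It remains to compute $\mu(f_0)$. We have $\partial_xf_0=\partial_xF_0$ and $\partial_zf_0=\partial_zF_0$. By additivity of the local intersection number $\iota$,
$$\mu(f_0)=\iota(x,\,z,\,\partial_yf_0)+\iota(x,\,A,\,\partial_yf_0)+\iota(y^2z^2+6x^{10},\ \partial_zf_0,\ \partial_yf_0).$$
The first term is $5$, and the second is $2(N-1)$. In the third, the weighted initial forms have degrees $10,9,10$. A common zero of these forms is a critical point of $F_0$, so it satisfies $x=A=yz=0$ and is the origin. By the weighted Bézout formula, the third term is $10\cdot9\cdot10/6=150$. The total is $2N+153$. ∎

**Proof of Corollary C.** For part 1, apply Theorem 2.2 with $r=1$, $d=2a(a+1)$ and $D_1=ad$. Then $E(0)=d$, and $E(t)=ad$ for $t\ne0$.

For part 2, add variables $X_1,X_2,X_3,Y_1,Y_2,Y_3$ and put
$$\begin{aligned}\tilde f_t={}&(z^2-y^3)^2+z^2(xy-X_1)^2+(x^2-X_3)^6+y^N\\&+Y_1(X_1-tz)+Y_2(X_2-ty)+Y_3(X_3-tX_2).\end{aligned}$$
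This family is linear in $t$. Take $X_1'=X_1-tz$, $X_2'=X_2-ty$ and $X_3'=X_3-tX_2$ as new coordinates. The first line becomes $f_t+\sum X_i'\psi_i$, where $f_t$ is the family of Theorem A. The $\psi_i$ are polynomials that vanish at the origin and do not involve the $Y$ variables.

With $Y_i'=Y_i+\psi_i$ we get $\tilde f_t=f_t+\sum X_i'Y_i'$. So $\tilde f_t$ has the same Milnor number and the same exponent as $f_t$. ∎

## 7. Specialization is the only constraint

### Equimultiple families

Let $X\subset\mathbb C^n\times T$ be an analytic germ containing $\{0\}\times T$. Assume that its fibres $X_\tau$ are equidimensional, all of the same positive dimension. Let $\mathcal M\subset\mathcal O_X^m$ be a coherent submodule such that $\mathcal O_X^m/\mathcal M$ has support $\{0\}\times T$.

Write $\mathcal M_\tau$ for the image of $\mathcal M$ in $\mathcal O_{X_\tau,0}^m$, and $e(\mathcal M_\tau)$ for its Buchsbaum–Rim multiplicity. We call the family *equimultiple* if $e(\mathcal M_\tau)$ is constant.

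Let $g_1,\dots,g_q$ generate $\mathcal M$. Define $\mathcal L(\mathcal M_\tau)$ as the infimum of the $\theta>0$ such that, for some $c>0$,
$$\max_i|\ell(g_i(p,\tau))|\ \ge\ c\,|\ell|\,|p|^\theta \tag{11}$$
for all linear forms $\ell$ on $\mathbb C^m$ and all $p\in X_\tau$ near $0$.

The Jacobian ideals of a μ-constant family form an equimultiple family, with $e=\mu$ and exponent $\mathcal L(f_\tau)$. The support condition holds by conservation of the total Milnor number. The augmented Jacobian modules of functions on isolated complete intersection singularities, with constant Milnor numbers, give further examples [GK, §5].

We use three published facts. The spaces need not be reduced.

**(F1)** [G, Proposition 1.11]. A section $h$ of a free module on an analytic germ is integrally dependent on the submodule generated by $g_1,\dots,g_q$ if and only if $|\ell(h(p))|\le C\max_i|\ell(g_i(p))|$ for some $C$, all linear forms $\ell$, and all $p$ near $0$.

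**(F2)** [KT, (6.7a), (6.8)]. On an equidimensional analytic germ of positive dimension, let $M\subset M'$ be submodules of finite colength of a free module. Then $e(M')\le e(M)$, with equality if and only if $M'$ is integrally dependent on $M$.

**(F3)** [GK, Proposition 1.1]. For $X\to T$ as above, let $\mathcal N\subset\mathcal O_X^m$ be coherent, with the support of $\mathcal O_X^m/\mathcal N$ contained in $\{0\}\times T$. Then $\tau\mapsto e(\mathcal N_\tau)$ is upper semicontinuous in the analytic Zariski topology.

The next lemma is the fibrewise form of the specialization principle [GK, Theorem 1.8].

**Lemma 7.1.** *Let $\mathcal M$ be equimultiple, and let $\mathcal M\subset\mathcal N\subset\mathcal O_X^m$ with $\mathcal N$ coherent. The set of $\tau$ for which $\mathcal N_\tau$ is integrally dependent on $\mathcal M_\tau$ is a closed analytic germ.*

*Proof.* By (F2) and equimultiplicity, this set is $\{\tau:e(\mathcal N_\tau)\ge e(\mathcal M_0)\}$. Apply (F3). ∎

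**Proposition 7.2.** *Let $\mathcal M$ be equimultiple and let $\theta>0$ be rational. The set of $\tau$ for which (11) holds, with some $c>0$, is a closed analytic germ.*

*Proof.* Write $\theta=k/l$ with $k,l$ positive integers. Let $X'$ be the analytic inverse image of $X$ under
$$(\zeta_1,\dots,\zeta_n,\tau)\mapsto(\zeta_1^l,\dots,\zeta_n^l,\tau),$$
and let $\mathcal M'\subset\mathcal O_{X'}^m$ be the submodule generated by $\mathcal M$.

The ring $\mathcal O_{X'_\tau,0}$ is free of rank $l^n$ over $\mathcal O_{X_\tau,0}$. Hence $X'_\tau$ is equidimensional of the same dimension as $X_\tau$, and the lengths defining the multiplicity are multiplied by $l^n$. So $e(\mathcal M'_\tau)=l^ne(\mathcal M_\tau)$, and $\mathcal M'$ is equimultiple.

Put
$$\mathcal N'=\mathcal M'+(\zeta_1^k,\dots,\zeta_n^k)\,\mathcal O_{X'}^m .$$
On $X'$ we have $|p|^\theta\asymp\max_i|\zeta_i|^k$. By (F1), inequality (11) holds at $\tau$ if and only if $\mathcal N'_\tau$ is integrally dependent on $\mathcal M'_\tau$. Apply Lemma 7.1. ∎

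### Proof of Theorem B

The implications (d)⇒(c)⇒(b) are immediate from the discussion above.

**(b)⇒(a).** The function $\mathcal L(\mathcal M_\tau)$ takes finitely many values. Given $\alpha>0$, choose a rational $\theta>\alpha$ such that no value lies in $(\alpha,\theta]$. Then $\{\tau:\mathcal L(\mathcal M_\tau)\le\alpha\}$ is exactly the set where (11) holds with exponent $\theta$. It is closed analytic by Proposition 7.2.

**(a)⇒(d).** It suffices to treat $n=3$, since we can add squares of new variables. The sublevel sets are closed, so after shrinking $T$ we may assume that $\varphi(0)$ is the least value of $\varphi$. Let the values be $\varphi_0<\varphi_1<\dots<\varphi_L$.

For each $i\ge1$, choose finitely many holomorphic functions on $T$ whose common zero set is $\{\varphi\le\varphi_{i-1}\}$, and give each of them the label $\varphi_i$. List all these functions as $\eta_2,\dots,\eta_r$, with labels $\nu_2,\dots,\nu_r$. They vanish at $0$, and
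$$\varphi(\tau)=\max\bigl(\{\varphi_0\}\cup\{\nu_j:\eta_j(\tau)\ne0\}\bigr). \tag{12}$$
Put $\eta_1=0$ and $\eta=(\eta_1,\dots,\eta_r):(T,0)\to(\mathbb C^r,0)$.

Choose an integer $a\ge\max(2,\varphi_L/\varphi_0)$, and let $d=2ra(a+1)$. Let $\kappa$ be any positive integer such that all $\kappa\varphi_i$ are integers and $\kappa\varphi_0\ge d$. Form the family (1) with
$$D_1=a(\kappa\varphi_0+1),\qquad D_j=\kappa\nu_j+1\quad(2\le j\le r).$$
All the $D_j$ exceed $d$. At $t=\eta(\tau)$, the terms $D_j/m_j(t)$ in the definition of $E(t)$ are as follows.

- For $j=1$, the term is $\kappa\varphi_0+1$.
- For $j\ge2$ with $\eta_j(\tau)\ne0$, it is $\kappa\nu_j+1$.
- For $j\ge2$ with $\eta_j(\tau)=0$, it is $(\kappa\nu_j+1)/a\le\kappa\varphi_0+1$.

By (12), $E(\eta(\tau))=\kappa\varphi(\tau)+1>d$. The two bounds in Theorem 2.2 therefore coincide, and
$$\mathcal L(f_{\eta(\tau)})=\kappa\,\varphi(\tau)$$
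for all $\tau$ near $0$. The family $f_{\eta(\tau)}$ is μ-constant, and it is trivialized by $\Phi_{\eta(\tau)}$. ∎
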